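\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The exact smoothness of the stable manifolds\\ of renormalization for unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This note determines how smooth the set of infinitely renormalizable $C^r$ unimodal maps with given bounded combinatorics is. The best known such set consists of the maps at which a period doubling cascade accumulates.

Put $J=[0,1]$. Let $C^r$ be the usual space of real functions on $J$, a H\"older space if $r$ is not an integer, with norm $\|\cdot\|_r$. A subscript $0$ on a function space indicates the functions vanishing at $0$. As in \cite{FMP}, let
\[U^r=\{f\in C^r: f(0)=1,\ f'<0,\ f(1)>-1\},\]
where $f$ stands for the unimodal map $\hat f(x)=f(x^2)$ of $[-1,1]$. We call $f$ {\it renormalizable} if, for some $p\ge2$ and with $\lambda=\hat f^p(0)$, the map $\lambda^{-1}\hat f^p(\lambda x)$ is again of this form. The least such $p$ is the {\it period}, and it defines the {\it renormalization} $Rf$. The order of the points $\hat f^j(0)$, $0\le j<p$, is a permutation. If $R^nf$ is defined for all $n$, the resulting sequence $\theta$ of permutations is the {\it type} of $f$. We fix a type $\theta$ whose periods are bounded, and put
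\[W^r=\{f\in U^r: f \mbox{ has type }\theta\}.\]
This is the set of maps with a given kneading sequence. It is also a global stable set of $R$.

For analytic maps such sets are analytic hypersurfaces. This goes back to Lanford \cite{La} and Lyubich \cite{Ly}, and was extended to general conjugacy classes in \cite{ALM} and \cite{CS2}. On $U^r$, however, the operator $R$ is not differentiable. Davie \cite{Da} overcame this for period doubling. De Faria, de Melo and Pinto \cite{FMP} then treated all bounded types. With $\alpha$ close to $1$, they proved that the local stable sets are $C^1$ hypersurfaces for $r\ge2+\alpha$, and that $W^r$ is an immersed $C^1$ hypersurface for $r\ge3+\alpha$. Embedded $C^1$ manifolds in the period doubling case appear in \cite{CT}. Clark and van Strien \cite{CS1} conjectured that conjugacy classes of smooth interval maps with hyperbolic periodic orbits are smooth connected manifolds. For the classes $W^r$ we know of no published result beyond $C^1$, however large $r$ is, and of no published obstruction.

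This leaves the question of how smooth $W^r$ really is. We shall answer it in terms of a number $\sigma=\sigma(\theta)$ with $0<\sigma<2$, defined in (1) below.

\medskip
{\it For every integer $r\ge3$, the set $W^r$ is an embedded hypersurface of class $C^\rho$ for all $\rho<r-\sigma$, and it is nowhere of class $C^\rho$ if $\rho>r-\sigma$.}
\medskip

Here a hypersurface is $C^\rho$ if it is locally the graph of a function with bounded Fr\'echet derivatives up to order $[\rho]$, the last one being H\"older of exponent $\rho-[\rho]$. We also treat nonintegral $r$, and we show that nothing is lost in $C^\infty$ or Gevrey families.

We need some known results. If an iterate of $R$ is defined at $f$, with total period $p$ and scaling factor $\lambda$, its {\it inner maps} are
\[\psi_j(y)=F^j(\lambda^2y),\qquad 0\le j<p,\qquad\mbox{where } F(y)=f(y)^2 .\]
They are diffeomorphisms of $J$ onto subintervals of $J$, and the renormalized map is $\lambda^{-1}f\circ\psi_{p-1}$. There are an iterate $T$ of $R$, a Banach space $\cA$ of real functions holomorphic on a fixed neighborhood of $J$ (with the sup norm), a compact set $K\subset\cA$, and $\tau<1$, with the following properties. We write $f_n=T^nf$, and $J_{n,j}(f)$ for the images of the inner maps of $T^n$ at $f$.

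\begin{enumerate}
\item[(I)] $T$ is a homeomorphism of $K$, and $K$ contains a map $k$ of type $\theta$. If $f\in W^3$, then $f_n$ is bounded in $C^2$ and $\|f_n-k_n\|_0\to0$. (\cite{Su}, \cite[Ch.~VI]{MS}, \cite[\S2]{FMP})

\item[(II)] For $f$ in $K$ or in $W^3$ we have $\sum_j|J_{n,j}|\le C\tau^n$, and the distance from $J_{n,j}$ to the other intervals of level $n$ is at least $c|J_{n,j}|$. The constants are uniform on $K$. (\cite{Su}, \cite[Ch.~VI]{MS})

\item[(III)] $T$ is analytic near $K$ in $\cA$, and $K$ is hyperbolic with one unstable direction. Thus there are $u_k\in\cA_0$ and $\nu_k\in\cA_0^*$, continuous in $k\in K$, with $\nu_k(u_k)=1$, and numbers $\delta_n(k)$ with $|\delta_n(k)|\ge c\tau^{-n}$, such that $DT^n(k)u_k=\delta_n(k)u_{k_n}$ and
\[\|DT^n(k)v-\delta_n(k)\nu_k(v)u_{k_n}\|_{\cA}\le C\tau^n\|v\|_{\cA},\qquad v\in\cA_0 .\]
(\cite{Ly}, \cite[Theorem 2.4]{FMP})

\item[(IV)] The local unstable curves of the points of $K$ have uniform size, and consist of quadratic-like maps with moduli bounded below. If such a map $h$ has the type of $k\in K$, then $\|h_n-k_n\|_0\le C\tau^n$, with $C$ uniform. (\cite{Ly}, \cite{Mc}, \cite{FMP})
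\end{enumerate}

Applying (IV) to backward orbits shows that $k$ is the only point of its local unstable curve having the type of $k$.

Set $Z_n(f,s)=\sum_j|J_{n,j}(f)|^{s-1}$. For $k\in K$ of type $\theta$ we define
\begin{equation}
\sigma=\inf\Big\{s:\ \sup_n\frac{Z_n(k,s)}{|\delta_n(k)|}<\infty\Big\}.
\end{equation}
Since $c^n\le|J_{n,j}|\le C\tau^n$, the quotient in (1) decays exponentially if $s>\sigma$, and grows exponentially along a subsequence if $s<\sigma$. Our theorems show that $\sigma$ does not depend on the choice of $k$.

Part A contains the positive results and Part B their converse. Part C specializes to period doubling. The letters $C,c$ denote positive constants which may change from line to line.

Finally, let $\Omega_\eps$ be the closed complex $\eps$-neighborhood of $J$, and put $\|v\|_{i,\eps}=\max_{l\le i}\sup_{\Omega_\eps}|v^{(l)}|$. Let $E_\eps$ be the space of functions holomorphic inside $\Omega_\eps$, of class $C^2$ up to the boundary and vanishing at $0$, with norm $\|\cdot\|_{2,\eps}$. For $\eps=0$ we mean $\|\cdot\|_i$ and $C^2_0$.

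\head{Part A}

We start with two formulas. Let $\psi_j$ be the inner maps of $T^n$ at $g$, and let $A_j=g_n'/(g\circ\psi_j)'$. The chain rule gives
\begin{equation}
DT^n(g)v=\Lambda v+(\Lambda v)(0)\,(2yg_n'-g_n),\qquad \Lambda v=\sum_jA_j\,v\circ\psi_j .
\end{equation}
For $g\in U^3$ this is a bounded operator on $C^s_0$, $0\le s\le2$. Fa\`a di Bruno's formula gives, for $i=2,3$,
\begin{equation}
g_n^{(i)}=\sum_jA_j(\psi_j')^i\,g^{(i)}\circ\psi_j+P_i .
\end{equation}
Here $P_i$ is a polynomial in $\lambda^{\pm1}$ and the $g^{(l)}\circ\psi_j$ with $l<i$, while $A_j$ and $\psi_j'$ are such polynomials with $l\le1$. Contracting inner maps make the leading term small. This splitting is used for composition operators in \cite[Theorem 3]{FK}, and estimates of this kind for $R$ are basic to \cite{Da} and \cite{FMP}.

The inner maps of $T^{m+n}$ at $g$ are the composites $\psi\circ\psi^*$, where $\psi$ is an inner map of $T^m$ at $g$ and $\psi^*$ one of $T^n$ at $g_m$. For $g\in K$, write $\psi_j$ as a composite of $n$ inner maps of $T$. By (II) the variation of $\log|\psi_j'|$ is at most $C\sum_i\tau^i$. Applying this to the partial composites and using the chain rule again, we get
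\begin{equation}
|\psi_j'|\asymp|J_{n,j}|,\qquad|\psi_j''|+|\psi_j'''|\le C|\psi_j'|,\qquad\|A_j^{\pm1}\|_2\le C|J_{n,j}|^{\mp1},
\end{equation}
uniformly in $n$. In particular $Z_{m+n}(k,s)\asymp Z_m(k,s)Z_n(k_m,s)$.

We shall use analytic smoothing, as in \cite{Ze}. Extend $v$ to a compactly supported function on the line by Seeley's operator. Multiply its Fourier transform by $\chi(\eps\xi)$, where $\chi\in C_c^\infty$ is real, even and equal to $1$ near $0$. Then add a constant to restore the value at $0$. The result $S_\eps v$ is entire, $S_\eps$ is bounded from $C^0$ to $\cA$, and
\begin{equation}
\|S_\eps v\|_{i,\eps}\le C_i\|v\|_i,\qquad\|v-S_\eps v\|_s\le C_{r,s}\,\eps^{r-s}\|v\|_r\quad(0\le s\le r).
\end{equation}
Also $S_\eps v\to v$ in $C^3$ if $v\in C^3$.

\head{Lemma 1:} $0<\sigma<2$.

\head{Proof:}
The quotient in (1) decays exponentially at $s=2$, and $|J_{n,j}|\ge c^n$. Hence $\sigma<2$.

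For the other inequality we use a simple real form of Dolgopyat's cancellation argument \cite{Do}. For the inner maps of $T^N$ at a point of $K$, put
\[Mw=\sum_j\frac{w\circ\psi_j}{\psi_j'},\qquad M^+H=\sum_j\frac{H\circ\psi_j}{|\psi_j'|}.\]
Choose $A\ge1$, independent of $N$, with $|\psi_j''|\le\frac A4|\psi_j'|$. Call $(w,H)$ a {\it pair} if $H>0$, $|w|\le H$ and $|w'|,|H'|\le AH$. Then $\max H\le e^A\min H$.

Of the first two inner maps of $T$, one is increasing and one is decreasing. So for large $N$ we have $|\psi_j'|\le\frac14$ for all $j$, and two of the $\psi_j$ have opposite orientations and images in a common interval of length $e^{-A}/A$. On this interval $w$ varies by at most $\min H$. The two corresponding terms therefore partly cancel, and
\[|Mw|\le M^+H-\min H\le(1-c_0)M^+H,\]
with $c_0\in(0,\frac12]$ uniform on $K$. Moreover $|(Mw)'|$ and $|(M^+H)'|$ are at most $\frac A2M^+H$. Thus $(Mw,(1-c_0)M^+H)$ is again a pair.

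Start from $w=u_k/k'$ and a constant $H$, and iterate. By (2) and (4),
\[|\delta_{iN}(k)|\le C(1-c_0)^iZ_{iN}(k,0).\]
Hence the quotient in (1) is unbounded for small $s>0$.

\medskip
The next two lemmas are close to the linear theory in \cite{Da} and \cite{FMP}. We prove them in the form we need.

\head{Lemma 2:} Let $0<s\le2$. There is $C=C(s)$ with the following property. Given $N$, if $\Pi=S_\eps$ with $\eps$ small enough, and $g$ is close enough to $k\in K$ in $U^3$, then
\[\|DT^N(g)(v-\Pi v)\|_s\le CZ_N(k,s)\|v\|_s,\qquad v\in C^s_0 .\]
The required smallness is uniform in $k$.

\head{Proof:}
For such $g$, (4) holds at level $N$ with the constants doubled. Let $s'$ be the largest integer less than $s$. The term of $A_j\,w\circ\psi_j$ which uses the full regularity of $w$ has size at most $\|A_j\|_0\|\psi_j'\|_0^s\|w\|_s$. Thus (2) gives
\begin{equation}
\|DT^N(g)w\|_s\le CZ_N(k,s)\|w\|_s+C_N\|w\|_{s'} .
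\end{equation}
Take $w=v-\Pi v$ and use (5).

\head{Lemma 3:} The $\nu_k$ extend to uniformly bounded functionals on $C^2_0$, and the estimate in (III) holds in the $C^2$ norm, with a larger $\tau<1$. Further, $\nu_k(w)\to0$ uniformly in $k$ if $\|w\|_1\to0$ and $\|w\|_2$ stays bounded.

\head{Proof:}
Apply Lemma 2 with $s=2$, and with $N$ so large that $CZ_N(\cdot,2)\le\frac12$ on $K$. Put $v_0=v$ and $v_{i+1}=DT^N(k_{iN})(v_i-\Pi v_i)$. Then $\|v_i\|_2\le2^{-i}\|v\|_2$, and
\[DT^{nN}(k)v=v_n+\sum_{i<n}DT^{(n-i)N}(k_{iN})\Pi v_i .\]
Define $\nu_k(v)=\sum_{i\ge0}\nu_{k_{iN}}(\Pi v_i)/\delta_{iN}(k)$. Applying (III) to each $\Pi v_i$, we see that the error at time $nN$ is at most
\[C\Big(2^{-n}+\sum_{i\ge0}2^{-i}\tau^{|n-i|N}\Big)\|v\|_2 .\]
The other times follow, since $DT$ is bounded on $C^2_0$. The estimate determines $\nu_k$ uniquely. So $\nu_k$ extends the original functional, and $\nu_{k_1}\circ DT(k)=\delta_1(k)\nu_k$. Together with (6), the estimate gives $|\nu_k(w)|\le C\tau^n\|w\|_2+C_n\|w\|_1$ for all $n$, which proves the last assertion.

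\medskip
Given $k\in K$ and small $\eps\ge0$, write $v\in E_\eps$ as $a(v)u_k+b(v)$, where $a(v)=\nu_k(v|_J)$. Put
\[|v|=\max\{|a(v)|,\ \|b(v)\|_{2,\eps}\}.\]
These norms are uniformly equivalent to $\|\cdot\|_{2,\eps}$. The base point $k$ will be clear from the context. The point of the next lemma is that its constants do not depend on $\eps$.

\head{Lemma 4:} For large $N$ we have $|\delta_N|\ge4$ on $K$, and there are $\eta,\eps_0,B>0$ with the following property. Let $0\le\eps\le\eps_0$ and $k\in K$, and let $g$ be real with $g(0)=1$ and $\|g-k\|_{3,\eps}\le\eta$. Then $g_N$ is defined, with the same permutations as $k_N$, its inner maps send $\Omega_\eps$ into $\Omega_{\eps/2}$, and

(a) $|DT^N(g)v-\delta_N(k)a(v)u_{k_N}|\le\frac18|v|$ for $v\in E_\eps$;

(b) $\|g_N-k_N\|_{3,\eps}\le\frac12\|g-k\|_{3,\eps}+B\|g-k\|_2$.

\head{Proof:}
Finitely many renormalizations of an infinitely renormalizable map persist under small $C^1$ perturbations. Let $z\in\Omega_\eps$, and let $x$ be the nearest point of $J$. By induction on $j$, the map $\psi_j$ is defined on $\Omega_\eps$, and $\psi_j(z)$, $\psi_j'(z)$ are within $C_N(\eta+\eps)$ of the corresponding values for $k$ at $x$. Indeed, this bound gives $|\psi_j'|\le\frac12$, and since $\psi_j(J)\subset J$ we get $\psi_j(\Omega_\eps)\subset\Omega_{\eps/2}$, so that the induction continues. The same bound then holds for $g^{(l)}(\psi_j(z))$, $l\le3$, because $k$ is analytic.

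Compare a derivative of order at most $2$ of $DT^N(g)v$ at $z$ with the same derivative of $DT^N(k)v$ at $x$. The coefficients of the terms containing $v''$ have total modulus at most $CZ_N(k,2)+C_N(\eta+\eps)$. The other terms contain $v$ or $v'$, and their coefficients and points of evaluation differ by at most $C_N(\eta+\eps)$. By Lemma 3, the left side of (a) is therefore at most $(C\tau^N+C_N(\eta+\eps))|v|$.

Similarly, comparing $g$ and $k$ at the same point $z$ in (3) gives
\[\|g_N-k_N\|_{3,\eps}\le(C\tau^N+C_N(\eta+\eps))\|g-k\|_{3,\eps}+C_N\|g-k\|_{2,\eps},\]
and $\|w\|_{2,\eps}\le\|w\|_2+\eps\|w\|_{3,\eps}$. It remains to choose first $N$, and then $\eta$ and $\eps_0$.

\medskip
From now on we replace $T$ by this $T^N$, which does not change $\sigma$. We also fix $k\in K$ of type $\theta$.

Call $v\in C^2_0$ {\it vertical} if $|a(v)|>\|b(v)\|_2$. Let $g,h$ be within $\eta$ of $k_n$ in $C^3$. Let $v^+=DT(g)v$, or else let $v=g-h$ and $v^+=Tg-Th$. Lemma 4(a), integrated along a segment in the second case, gives the following {\it cone property}.

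\medskip
{\it If $v$ is vertical, then so is $v^+$; moreover $|v^+|\ge3|v|$, and $a(v^+)$ has the sign of $\delta_1(k_n)a(v)$. If $v^+$ is not vertical, then $|v^+|\le\frac18|v|$.}

\head{Theorem 1:} Let $f\in W^3$. There are a polynomial $e$ with $e(0)=0$, a number $t_0>0$, a ball $\cN$ about $f$ in $U^3$, and a function $\Phi:\cN\to[-t_0/2,t_0/2]$, Lipschitz for the $C^2$ norm, such that for $g\in\cN$ and $|t|\le t_0$,
\[g+te\in W^3\quad\mbox{if and only if}\quad t=\Phi(g).\]

\head{Proof:}
By (I) and interpolation, $\|f_n-k_n\|_1\to0$. Then (3) gives
\[\|f_{n+1}-k_{n+1}\|_i\le\tfrac12\|f_n-k_n\|_i+o(1),\]
first for $i=2$ and then for $i=3$. So $\|f_n-k_n\|_3\to0$. Let $\eta_1=\min\{\eta,\eta/2B\}$, and fix $m$ with $\|f_n-k_n\|_3\le\eta_1/4$ for $n\ge m$.

The intervals $J_{m,j}(f)$ are disjoint. Choose $v\in C^2_0$ equal to $(u_{k_m}/A_j)\circ\psi_j^{-1}$ on one of them and to $0$ on the others. Then $DT^m(f)v=u_{k_m}$ by (2). Approximate $v$ in $C^2_0$ by a polynomial $e$. For all $g$ in a small ball $\cN_0$ about $f$ in $U^3$, we have
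\begin{equation}
\|g_m-k_m\|_3\le\eta/2,\qquad|DT^m(g)e-u_{k_m}|\le\tfrac14 .
\end{equation}

Call $g\in\cN_0$ {\it trapped} if $\|g_n-k_n\|_2\le\eta_1$ for all $n\ge m$. As long as this inequality holds, Lemma 4(b) gives $\|g_{n+1}-k_{n+1}\|_3<\eta$, so the orbit continues and the cone property applies. Thus trapped maps have type $\theta$. The difference of two trapped orbits is bounded, and so is never vertical. In particular, if $\cN_0$ is small, comparison with $f_n$ shows that every trapped $g$ satisfies $\|g_n-k_n\|_2\le\eta_1/2$ for $n\ge m$. Comparison with $k_n$, and Lemma 4(b), show that $\|g_n-k_n\|_3\to0$ uniformly over trapped $g$.

We claim that every $g\in W^3$ close to $f$ is trapped. Suppose that a sequence of untrapped maps $g\in W^3$ tends to $f$. Fix a small $\eta_2\le\eta_1$, and a time after which $\|f_n-k_n\|_2<\eta_2/2$. Let $n=n(g)$ be the first later time with $\|g_n-k_n\|_2>\eta_2$. This distance is at most $C\eta_2$, and $n(g)\to\infty$. Along a subsequence, $g_{n-l}\to h_{-l}$ in $C^2$ and $k_{n-l}\to\kappa_{-l}\in K$ for each $l\ge0$. Clearly $h_0\ne\kappa_0$.

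Since $\eta_2$ is small, the local unstable curve of $\kappa_0$ contains a point $\tilde h$ with $a(h_0-\tilde h)=0$, whose backward orbit $\tilde h_{-l}$ stays within $\eta/2$ of $\kappa_{-l}$ in $C^3$. The integrated form of Lemma 4(a) passes to the limit. So none of the differences $h_{-l}-\tilde h_{-l}$ is vertical, and $|h_0-\tilde h|\le C8^{-l}$ for all $l$. Hence $h_0=\tilde h$.

Now $g_n$ and $k_n$ have the same kneading sequence. Neither $h_0$ nor $\kappa_0$ has a periodic critical point, for otherwise the critical orbits of nearby maps would be attracted to a cycle. So the kneading sequences pass to the limit, and $h_0$ has the type of $\kappa_0$. This contradicts (IV) and proves the claim. We shrink $\cN_0$ accordingly.

Choose $t_0$, and then $\cN$, so that $g+te\in\cN_0$ for $g\in\cN$ and $|t|\le t_0$. By (7),
\[|T^m(g+te)-T^m(h+t'e)-(t-t')u_{k_m}|\le\tfrac14|t-t'|+C\|g-h\|_2 .\]
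If both maps are trapped, the difference of their $m$-th renormalizations is not vertical. Hence $|t-t'|\le C\|g-h\|_2$. This gives uniqueness, the Lipschitz bound, and the bound $t_0/2$ if $\cN$ is small.

For existence, let $d_n(t)=T^n(g+te)-f_n$. Let $I_\pm$ be the set of $t\in[-t_0,t_0]$ such that, for some $n\ge m$, the orbit lies in the open $C^3$ balls of radius $\eta$ about $k_m,\dots,k_n$, the vector $d_n(t)$ is vertical, and $\pm a(d_n(t))/\delta_{n-m}(k_m)>0$. These sets are relatively open, and they are disjoint by the cone property. Also $\pm t_0\in I_\pm$ if $\cN$ is small. So some $t$ lies in neither set. For this $t$, induction gives $|d_n|\le8^{m-n}|d_m|$, and $g+te$ is trapped.

\medskip
We keep this notation for the rest of the paper. The next lemma describes the tangent hyperplane, and is the place where $\sigma$ enters.

\head{Lemma 5:} Let $g$ be trapped. There are functionals $\mu_n$ on $C^2_0$, $n\ge m$, such that $\mu_{n+1}\circ DT(g_n)=\mu_n$, $\mu_n(DT^n(g)e)=1$, and
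\[\|\mu_n\|\asymp|\mu_n(u_{k_n})|=|\delta_n(k)|^{-1}\exp(o(n)).\]
The functional $\mu_g=\mu_m\circ DT^m(g)$ satisfies
\[|\mu_g(v)|\le C_s\|v\|_s\qquad(v\in C^2_0,\ \sigma<s<2).\]
These estimates are uniform in $g$. If $g=h+\Phi(h)e$, and $\Phi$ has a derivative at $h$ in the direction $v\in C^3_0$, then that derivative is $-\mu_g(v)$.

\head{Proof:}
Let $v\in C^2_0$. The connectedness argument just used shows that, for exactly one number $\ell_n(v)$, the linearized orbit of $v-\ell_n(v)u_{k_n}$ starting at time $n$ is never vertical. This is the same as saying that the orbit is bounded. Hence $\ell_n$ is linear, $\ell_n(u_{k_n})=1$, and $|\ell_n(v)-a(v)|\le\|b(v)\|_2$.

The vectors $e_n=DT^n(g)e$ satisfy $\|b(e_n)\|_2\le\frac13|a(e_n)|$, by (7) and Lemma 4(a). So $|\ell_n(e_n)|\asymp|a(e_n)|$. Put $\mu_n=\ell_n/\ell_n(e_n)$. The vectors $(DT(g_n)-DT(k_n))e_n/a(e_n)$ are bounded in $C^2$ and tend to $0$ in $C^1$, uniformly in $g$. Lemma 3 then gives $a(e_{n+1})/a(e_n)=\delta_1(k_n)+o(1)$. This proves the assertions about $\mu_n$.

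Next take $N$ large, and apply Lemma 2 with the exponents $s$ and $2$ and a single $\Pi$. It applies to $g_n$ for all $n\ge n_0$, with $n_0\ge m$ independent of $g$. Put $n_i=n_0+iN$, and
\[v_0=DT^{n_0}(g)v,\qquad v_{i+1}=DT^N(g_{n_i})(v_i-\Pi v_i).\]
Then $\|v_i\|_2$ is bounded, so that $\mu_{n_i}(v_i)\to0$ and
\[\mu_g(v)=\sum_{i\ge0}\mu_{n_i}(\Pi v_i).\]
Since $Z_n$ is multiplicative up to constants, $\|v_i\|_s\le C_NC^iZ_{n_i}(k,s)\|v\|_s$, where $C$ is independent of $N$. The $i$-th term of the series is therefore at most
\[C_NC^i\exp(o(n_i))\frac{Z_{n_i}(k,s)}{|\delta_{n_i}(k)|}\,\|v\|_s .\]
As $s>\sigma$, these bounds are summable if $N$ is large enough.

For the last assertion, let $d$ be the directional derivative. The orbit of $h+tv+\Phi(h+tv)e$ never differs from that of $g$ by a vertical vector. Dividing by $t$ and letting $t\to0$, we find that the linearized orbit of $v+de$ is never vertical. Thus $\mu_g(v)+d=0$.

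\medskip
We now show that, at a map which is analytic on $\Omega_\eps$, the function $\Phi$ has radius of analyticity of the order of $\eps$ at least. The first power of $\eps$ is what makes the final result sharp.

\head{Lemma 6:} For each $L$ there is $c>0$ such that the following holds for small $\eps$. If $h\in\cN$ and $\|h\|_{3,\eps}\le L$, there is a holomorphic function on $\{v\in E_\eps:\|v\|_{2,\eps}<c\eps\}$, bounded by $t_0$, which equals $\Phi(h+v)$ whenever $v$ is real and $h+v\in\cN$.

\head{Proof:}
Let $g=h+\Phi(h)e$ and $\eps'=c_1\eps$. If $c_1$ is small, the inner maps of $T^m$ at $g$ send $\Omega_{\eps'}$ into $\Omega_{\eps/2}$, where $|g^{(4)}|\le C/\eps$. Hence passing from $J$ to $\Omega_{\eps'}$ increases the two norms in (7) by at most $Cc_1$. We fix $c_1$ so that they are at most $\eta$ and $\frac13$. Since $g$ is trapped, Lemma 4(b) gives $\|g_n-k_n\|_{3,\eps'}\le\eta$ for all $n\ge m$.

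Let $w\in E_{\eps'}$ have norm at most a small multiple of $\eps$. Replacing $g_n$ by $g_n+w$ moves $\lambda$ and the inner maps by $O(|w|)$. Their values therefore stay in $\Omega_{3\eps'/4}$, where $g_n+w$ has bounded third derivative by Cauchy's estimate. It follows that
\[w\mapsto T(g_n+w)-g_{n+1}\]
is a holomorphic map of this ball into $E_{\eps'}$, bounded by $C\eps$ uniformly in $n$. The same is true of $v\mapsto T^m(g+v)-g_m$, as a map from a ball of $E_\eps$ into $E_{\eps'}$.

By Cauchy's estimate these maps have second derivative $O(1/\eps)$ on the balls of half the radius. So Lemma 4(a) shows that, for $|w|\le c_2\eps$,
\[T(g_n+w)-g_{n+1}=\delta_1(k_n)a(w)u_{k_{n+1}}+Y_n(w),\]
where $Y_n(0)=0$ and $Y_n$ has Lipschitz constant $\frac14$. A sequence $g_n+w_n$, $n\ge m$, with $w_n=a_nu_{k_n}+b_n$ and $b_m=b$, is an orbit exactly when
\[b_{n+1}=b(Y_n(w_n)),\qquad a_n=\frac{a_{n+1}-a(Y_n(w_n))}{\delta_1(k_n)} .\]
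For $|b|<c_2\eps$ these equations define a contraction, with constant $\frac5{16}$, of the sequences with $\sup_n|w_n|\le c_2\eps$. Its fixed point is holomorphic in $b$. Write $a_m=\Gamma(b)$; then $|\Gamma(b)|\le\frac12|b|$.

Put $X(v,t)=a(w)-\Gamma(b(w))$, where $w=T^m(g+v+te)-g_m$. This function is holomorphic and $O(\eps)$ on a ball of radius $c_3\eps$. Also
\[X(0,0)=0,\qquad|\partial_tX(0,0)|\ge\tfrac23-\tfrac12\cdot\tfrac13=\tfrac12 .\]
Rescale the variables and the values by $1/\eps$. The implicit function theorem, with Cauchy's estimates, gives a holomorphic solution $t(v)=O(\eps)$ of $X=0$ for $\|v\|_{2,\eps}<c\eps$.

If $v$ is real, then so is $t(v)$. The orbit of $g+v+t(v)e$ then stays within $C\eps$ of that of $g$ in $C^2$. If $h+v\in\cN$, this map is therefore trapped, and $\Phi(h+v)=\Phi(h)+t(v)$.

\medskip
Fix a smaller ball $\cN_1$ about $f$ in $U^3$ such that, for all small $\eps$, the operator $S_\eps$ maps the concentric ball of twice the radius into $\cN$. This is possible because $\|S_\eps g-f\|_3\le C\|g-f\|_3+o(1)$.

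\head{Theorem 2:} Let $r\ge3$ be real, and let $\rho<r-\sigma$. Then $\Phi$ is of class $C^\rho$ on every $C^r$-bounded convex open subset of $\cN_1\cap U^r$. Hence $W^r$ is an embedded $C^\rho$ hypersurface of $U^r$.

\head{Proof:}
Choose $s\in(\sigma,2)$ and $\vartheta<1$ with $\rho<\vartheta(r-s)$. Let
\[\Psi_\eps=\Phi\circ S_{\eps/2}-\Phi\circ S_\eps .\]
By Theorem 1, $\Phi\circ S_\eps\to\Phi$ uniformly. By Lemma 6 and (5), $\Phi\circ S_\eps$ is real analytic. Moreover $\zeta\mapsto\Psi_\eps(g+\zeta v)$ extends to a function holomorphic and uniformly bounded on $|\zeta|<c\eps$, whenever $\|v\|_r\le1$.

Lemma 6 also shows that $\Phi$ is differentiable along the segment from $S_\eps g$ to $S_{\eps/2}g$. So Lemma 5 gives, at real points,
\[|\Psi_\eps(g)|\le C\|S_{\eps/2}g-S_\eps g\|_s\le C\eps^{r-s}.\]
Apply the two-constants theorem in the two halves of the disc $|\zeta|<c\eps$. The diameter has harmonic measure at least $\vartheta$ at all points with $|\zeta|\le c_\vartheta\eps$. Cauchy's estimate and polarization now give
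\begin{equation}
\|D^j\Psi_\eps(g)\|\le C^{j+1}j!\,\eps^{-j}\,(\eps^{r-s})^\vartheta .
\end{equation}
Interpolating between consecutive values of $j$, we see that the $C^\rho$ norm of $\Psi_\eps$ is $O(\eps^{\vartheta(r-s)-\rho})$. This is summable over $\eps=2^{-n}$, and so $\Phi$ is $C^\rho$.

Finally, $W^r$ is locally the zero set of $\Phi$, and $\Phi(g+te)=\Phi(g)-t$.

\medskip
Families of maps are usually assumed to be only jointly smooth in the parameter and the variable. The same proof covers them.

\head{Theorem 3:} Let $G(\alpha,\cdot)\in\cN_1$ for $\alpha$ in an open subset of ${\bf R}^d$, and put $\phi(\alpha)=\Phi(G(\alpha,\cdot))$.

(a) If $G$ is of class $C^r$, where $3\le r\le\infty$, then $\phi$ is $C^\rho$ for all $\rho<r-\sigma$.

(b) If $G$ extends to a neighborhood as a Gevrey function of order $\gamma>1$, then $\phi$ is Gevrey of order $\gamma$.

\noindent Thus, where the family is transversal to $W^3$, that is, where $\nabla\phi\ne0$, the parameters of type $\theta$ form a hypersurface of the same class as $\phi$.

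\head{Proof:}
The statement is local, so we may extend $G$ to a compactly supported function on ${\bf R}^{d+1}$ of the same class. Let $G_\eps$ be obtained by cutting off $\hat G$ smoothly at frequency $Q$, and then adding a function of $\alpha$ so that $G_\eps(\alpha,0)=1$. In case (a) we may assume that $r<\infty$, and we take $Q=1/\eps$. In case (b) we have $|\hat G(\xi)|\le C\exp(-c|\xi|^{1/\gamma})$, and we take $Q=(c'/\eps)^{\gamma/(\gamma-1)}$ with $c'$ small.

In both cases the derivatives of $G_\eps$ of order at most $3$ are bounded within $2\eps$ of the real space, and $G_\eps\to G$ in $C^3$ on the region considered. By Lemma 6, $\Phi(G_\eps(\alpha,\cdot))$ is holomorphic and bounded within $c\eps$ of the real parameters. The error $\|G_\eps(\alpha,\cdot)-G(\alpha,\cdot)\|_s$ is $O(\eps^{r-s})$ in case (a), and $O(\exp(-c\eps^{-1/(\gamma-1)}))$ in case (b). So (8) holds with this error in place of $\eps^{r-s}$. This proves (a), and (b) follows from
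\[\sum_nj!\,2^{nj}\exp(-c2^{n/(\gamma-1)})\le C^{j+1}j!^{\gamma}.\]

\head{Part B}

We turn to the converse of Theorem 2. The first step is to show that the exponent in Lemma 5 cannot be lowered, even near a small piece of the attractor.

\head{Lemma 7:} Let $g\in C^\infty$ be trapped, and let $J_*$ be one of the intervals $J_{l,i}(g)$ lying in $(0,1)$. If $0<s<\sigma$, then $\mu_g$ is unbounded for the norm $\|\cdot\|_s$ on the smooth functions supported in any given neighborhood of $J_*$.

\head{Proof:}
Since $\|g_n-k_n\|_3\to0$, the proof of (4) applies to $g$. Write corresponding inner maps of $T^n$ at $g$ and at $k$ as composites of $n$ factors. Apart from a fixed number of them, the factors are contractions by $\frac12$, and the $i$-th factors differ by $o(1)$ in $C^2$ as $i\to\infty$. The chain rule gives $|J_{n,j}(g)|=|J_{n,j}(k)|\exp(o(n))$, uniformly in $j$.

Let $n$ be large. On each $J_{n,j}=J_{n,j}(g)$ contained in $J_*$, put
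\[v_j=|J_{n,j}|^{s-1}\,(u_{k_n}/A_j)\circ\psi_j^{-1}.\]
By (4), $|v_j^{(i)}|\le C|J_{n,j}|^{s-i}$ for $i\le2$. Extend $v_j$ smoothly, with bounds of the same form, to a function supported within $c|J_{n,j}|/3$ of $J_{n,j}$, where $c$ is the constant in (II). The supports are disjoint, so $v=\sum v_j$ satisfies $\|v\|_s\le C$. Since $u_{k_n}(0)=0$, formula (2) gives
\[DT^n(g)v=Z^*u_{k_n},\qquad Z^*=\sum_{J_{n,j}\subset J_*}|J_{n,j}|^{s-1}.\]
The intervals of level $n$ inside any interval of level $l$ are the images of the $J_{n-l,j}(g_l)$ under a fixed diffeomorphism. So $Z^*\asymp Z_n(g,s)$. By Lemma 5,
\[|\mu_g(v)|=Z^*|\mu_n(u_{k_n})|=\exp(o(n))\,Z_n(k,s)/|\delta_n(k)| ,\]
and this is unbounded since $s<\sigma$.

\head{Theorem 4:} Let $r\ge3$, and let $f\in W^r$ be a $C^r$ limit of smooth maps. (This is no restriction when $r$ is an integer.) If $\rho>r-\sigma$, then $W^r$ is not of class $C^\rho$ in any neighborhood of $f$.

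\head{Proof:}
Suppose that it is. We may assume that $\rho$ is not an integer and that $\rho<r$. Note that $\rho>1$. By the implicit function theorem, $\Phi$ is $C^\rho$ on a ball about $f$ in $U^r$. This ball contains a smooth map $g\in\cN_1$ of type $\theta$, namely $h+\Phi(h)e$ for a smooth $h$ close to $f$. Choose $s$ and $\beta>0$ with
\[r+2\beta-\rho<s<\sigma .\]
We shall translate a piece of the attractor by a change of coordinates, and deduce that $\mu_g$ is bounded for $\|\cdot\|_s$ near that piece.

Take $J_*$ as in Lemma 7. It has a compact neighborhood $V\subset(0,1)$ with $F(V)\cap V=\emptyset$, where $F(y)=g(y)^2$. Choose open intervals $J_*\subset V_3\Subset V_2\Subset V_1\Subset{\rm int}\,V$. Let $H_t$ be the flow of a smooth vector field which is supported in $V$ and equals $1$ on $V_1$. Put
\[h_t(x)={\rm sgn}(x)\sqrt{H_t(x^2)},\qquad g^t=h_t\circ g\circ H_t^{-1}.\]
Then $g^t$ is a smooth curve of smooth maps. They have type $\theta$, because $h_t$ conjugates the corresponding unimodal maps.

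The map $w\mapsto h_t^{-1}\circ w\circ H_t$ is a smooth diffeomorphism of $U^5$ which preserves $W^5$. If $v$ is small and supported in $V_2$, and $t$ is small, it sends $g^t+v$ to $g+v(\cdot+t)$; here we use $F(V)\cap V=\emptyset$. By Theorem 2 and Lemma 5, the tangent hyperplane of $W^5$ at $g^t$ is the kernel of $\mu_{g^t}=-D\Phi(g^t)$, and $\mu_{g^t}(e)=1$. Hence, for smooth $v$ supported in $V_2$,
\begin{equation}
\mu_g(v(\cdot+t))=-q(t)\,D\Phi(g^t)v,\qquad q(t)=\mu_g\Big(\frac{e\circ H_t}{h_t'\circ g}\Big).
\end{equation}
The function $q$ is smooth.

Fix an integer $l>\rho$. Let $\Delta_\eps$ denote the forward difference of order $l$ and step $\eps$ in the variable $t$, evaluated at $t=0$. We claim that, if $\eps$ is small, $v$ is supported in $V_2$, and $\|v\|_j\le C_j\eps^{r+2\beta-j}$ for all integers $j\ge0$, then
\begin{equation}
|\Delta_\eps\,\mu_g(v(\cdot+t))|\le C\eps^\rho ,
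\end{equation}
where $C$ depends on $v$ only through the $C_j$.

Indeed $\|v\|_r=O(\eps^{2\beta})$. So $t\mapsto q(t)\Phi(g^t+\zeta v)$ is bounded in $C^\rho$ near $t=0$, uniformly for $\zeta\in[-1,1]$. Its difference $\Delta_\eps$ is therefore $O(\eps^\rho)$. We must extract the part which is linear in $\zeta$.

Let $\eps'=\eps^{1+\beta}$ and $S=S_{\eps'}$. By (5), $\|Sv-v\|_5$ and $\|Sg^t-g^t\|_5$ are smaller than any power of $\eps$. Also $\|Sv\|_{2,\eps'}\le C\eps^\beta\eps'$, because $r\ge3$. By Lemma 6 the function
\[\Xi(\zeta)=\Delta_\eps\big[q(t)\Phi(Sg^t+\zeta Sv)\big]\]
is holomorphic and uniformly bounded for $|\zeta|<c\eps^{-\beta}$. By the Lipschitz bound in Theorem 1, it is $O(\eps^\rho)$ on $[-1,1]$. Its Taylor polynomial of a fixed degree greater than $\rho/\beta$ differs from it by $O(\eps^\rho)$ on $[-1,1]$. The coefficients of this polynomial are thus $O(\eps^\rho)$, and in particular $\Xi'(0)=O(\eps^\rho)$.

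By Theorem 2, $D\Phi$ is Lipschitz near $g$ in $U^5$. So we may replace $D\Phi(Sg^t)Sv$ by $D\Phi(g^t)v$ in $\Xi'(0)$, with an error smaller than any power of $\eps$. Now (10) follows from (9).

Let $w$ be smooth and supported in $V_3$, with $\|w\|_s\le1$. Take a Littlewood--Paley decomposition $w=w_*+\sum_{n\ge n_0}w_n$ on the line, with $n_0$ large and fixed. Here $\|w_*\|_2\le C$, and the spectrum of $w_n$ lies in $2^{n-1}\le|\xi|\le2^{n+1}$. Put $\eps=2^{-n}$, and define $v_n$ by
\[\hat v_n(\xi)=(\exp(i\eps\xi)-1)^{-l}\,\hat w_n(\xi).\]
Then $w_n=\Delta_\eps v_n(\cdot+t)$. Further, $v_n$ is the convolution of $w$ with a dilate of a fixed Schwartz function all of whose moments vanish. So $\|v_n\|_j\le C_j\eps^{s-j}$ for all $j$. Outside any neighborhood of $\overline{V_3}$, the function $v_n$ and its derivatives are smaller than any power of $\eps$.

We may therefore multiply $v_n$ by a fixed cutoff supported in $V_2$, at a negligible cost, and apply (10) to $\eps^{r+2\beta-s}$ times the result. Extend $\mu_g$ to $C^2$ by $\mu_g(1)=0$. We obtain
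\[|\mu_g(w_n)|\le C2^{-n(s+\rho-r-2\beta)} .\]
The series for $w$ converges in $C^2$, and so $|\mu_g(w)|\le C$. This contradicts Lemma 7.

\medskip
Since $\sigma>0$, Theorem 4 shows that $W^r$ is never as smooth as the maps of which it consists. Since $\sigma<2$, the loss is always less than two derivatives.

\head{Part C}

Now let $\theta$ be the period doubling type. Then $K$ may be taken to be the Feigenbaum fixed point $k$. Counting levels by iterates of $R$, we have $\delta_n=\delta^n$, where $\delta=4.669\ldots$ is Feigenbaum's constant. (See \cite{La}; the bounds in \cite{EE} give $\delta>2$, which is all that we use.) The intervals $J_{n,j}$ are the $2^n$ cylinders of the two contractions
\[\psi_0(y)=\lambda^2y,\qquad\psi_1(y)=k(\lambda^2y)^2 .\]

\head{Theorem 5:} For period doubling, $\sigma$ is the unique solution of
\[\lim_{n\to\infty}\frac1n\log\sum_j|J_{n,j}|^{\sigma-1}=\log\delta ,\]
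and $0<\sigma<1$. Hence, for every integer $r\ge3$, the maps in $U^r$ of period doubling type form an embedded hypersurface which is of class $C^{r-1}$ but nowhere of class $C^r$.

\head{Proof:}
Since $Z_n$ is multiplicative up to constants, $P(s)=\lim n^{-1}\log Z_n(k,s)$ exists. The bounds $c^n\le|J_{n,j}|\le C\tau^n$ show that $P$ is continuous and strictly decreasing. So (1) gives $P(\sigma)=\log\delta$. As $P(1)=\log2<\log\delta$, we have $\sigma<1$. Lemma 1 and Theorems 2 and 4 give the rest.

\medskip
Remark: The familiar numerical values for $k$ give $0.159<\lambda^2<0.160$ and $0.36<|\psi_1'|<0.49$. Inserting them in $P$ places $\sigma$ between $0.38$ and $0.43$. Thus about two fifths of a derivative is lost. These figures are not used in any proof.

\medskip
Several questions remain.

1. What happens at the endpoint $\rho=r-\sigma$?

2. Is $\sigma<1$ for every bounded type? By (1), this asks whether $|\delta_n|$ always grows exponentially faster than the period of the $n$-th renormalization.

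3. Is there a corresponding exponent for unbounded combinatorics, or for multimodal maps?

\end{document}
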